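\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Complete graph immersions and clique number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lescure and Meyniel, and later Abu-Khzam and Langston, conjectured that every graph of chromatic number $t$ contains an immersion of $K_t$. We prove this for all graphs that have no clique of linear size, and do so even for list coloring. That is, there is an absolute constant $c>0$ such that every graph with list chromatic number at least $t$ and clique number at most $ct$ contains an immersion of $K_t$. The result is exact: $K_t$ cannot be replaced by $K_{t+1}$, even for bipartite graphs.
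\end{abstract}

\section{Introduction}

All graphs are finite and simple, and $\omega(G)$ is the clique number of $G$. A graph $G$ contains an \emph{immersion} of $H$ if the vertices of $H$ can be mapped to distinct \emph{branch vertices} of $G$, and the edges of $H$ to edge-disjoint paths joining the corresponding branch vertices. The paths may pass through other branch vertices; if they do not, the immersion is \emph{strong}. Containment of an immersion is a transitive relation.

Hadwiger conjectured that chromatic number $t$ forces a $K_t$-minor, and a counterexample was recently announced~\cite{openai}. The corresponding question for immersions remains open.

\begin{conjecture}[Lescure and Meyniel~\cite{LM}, Abu-Khzam and Langston~\cite{AL}]\label{conj}
Every graph of chromatic number at least $t$ contains an immersion of $K_t$.
\end{conjecture}

The conjecture holds for $t\le 7$~\cite{LM,DKMO}. DeVos et al.~\cite{DDFMMS} showed that minimum degree $200t$ forces an immersion of $K_t$, and Dvo\v{r}\'ak and Yepremyan~\cite{DY} lowered this to $11t+7$. Gauthier, Le and Wollan~\cite{GLW} obtained $7t+7$, and showed that chromatic number $3.54t+4$ suffices. Liu, Wang and Yang~\cite{LWY} proved the conjecture up to a factor $1+o(1)$ for graphs that exclude a fixed bipartite subgraph. The exact statement is known for graphs with at most $(1.64-o(1))t$ vertices, by Fox, Pach and Suk~\cite{FPS}, and for graphs of independence number two, by Dahlke~\cite{Dahlke}; see also Deng and Wu~\cite{DW}.

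We prove the exact statement with no restriction on the order, the degrees or the independence number. We only exclude cliques whose size is proportional to $t$.

\begin{theorem}\label{main}
There exists $c>0$ such that, for every positive integer $t$, every graph $G$ with list chromatic number at least $t$ and $\omega(G)\le ct$ contains an immersion of $K_t$.
\end{theorem}

Thus every counterexample to Conjecture~\ref{conj} has more than $ct$ pairwise adjacent vertices. Theorem~\ref{main} is best possible. Indeed, for $m\ge (t-1)^{t-1}$ the graph $K_{t-1,m}$ has list chromatic number $t$, but it has at most $t-1$ vertices of degree at least $t$, and hence no immersion of $K_{t+1}$.

We do not settle Conjecture~\ref{conj} in full. Our constant $c$ comes from the regularity lemma and is very small, and the immersions we find need not be strong.

Section~\ref{sec:prelim} develops the coloring and routing tools, and Section~\ref{sec:main} combines them to prove Theorem~\ref{main}.

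\section{Preliminary results}\label{sec:prelim}

For sets $X,Y$ of vertices, $e(X)$ is the number of edges inside $X$, $e(X,Y)$ is the number of adjacent pairs in $X\times Y$, and $\partial X$ is the set of edges leaving $X$. We write $a\ll b$ when $a$ is chosen sufficiently small in terms of $b$. We use Szemer\'edi's regularity lemma and the usual concentration inequalities freely.

\begin{lemma}\label{lem:almost}
Let $\eta>0$. A graph with at least $(1+\eta)t$ vertices and at most $\eta^2t^2/100$ non-edges contains an immersion of $K_t$.
\end{lemma}
\begin{proof}
Delete the at most $\eta t/5$ vertices with more than $\eta t/10$ non-neighbors, and choose $t$ branch vertices among the rest. Join the non-adjacent pairs greedily by edge-disjoint paths of length two through the other remaining vertices. There are at least $4\eta t/5$ of these, and each end of a pair rules out at most $\eta t/10$.
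\end{proof}

We need two results on list coloring. In the first, $\omega(v)$ is the size of a largest clique containing $v$.

\begin{theorem}[Kelly and Postle~\cite{KP}]\label{thm:KP}
Let $H$ be a graph of sufficiently large maximum degree $\Delta$. If every vertex $v$ satisfies $|L(v)|\ge\omega(v)+\log^{10}\Delta$ and $|L(v)|\ge\frac{329}{330}(\deg v+1)+\frac1{330}\omega(v)$, then $H$ is $L$-colorable.
\end{theorem}

The second says that dense graphs with small cliques can be colored from lists whose size is about half the degree. It is a counterpart of the bound of Kostochka and Stiebitz~\cite{KS} on the size of critical graphs of bounded clique number. The embedding step in its proof is the Ramsey--Tur\'an argument of Erd\H{o}s, Hajnal, S\'os and Szemer\'edi~\cite{EHSS}.

\begin{lemma}\label{lem:list}
For all $C\ge1$ and $0<\eps<1$ there is $c>0$ such that the following holds for large $t$. Let $H$ have at most $Ct$ vertices and $\omega(H)\le ct$. Let $L$ assign lists of size at most $t$ such that
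\[e(X)\le\sum_{v\in X}\bigl(|L(v)|-\eps t\bigr)\quad\text{for every }X\subseteq V(H).\]
Then $H$ is $L$-colorable.
\end{lemma}
\begin{proof}
Every list has size at least $\eps t$. Map the colors independently at random to a palette of $\lceil20/\eps\rceil t$ new colors; a proper coloring from the images of the lists gives an $L$-coloring. Reserve each new color with probability $\eps/10$. With high probability, each image contains at least $\eps^2t/20$ reserved colors and at least $|L(v)|-\eps t/2$ others. From now on $L(v)$ denotes the set of these other colors, so the hypothesis holds with $\eps/2$. It suffices to color all but $\eps^2t/20$ vertices, since the rest can get distinct reserved colors.

Choose $c\ll\eps'\ll d\ll 1/r\ll\eps,1/C$, where $r$ is an integer. Implicit constants depend only on $C$ and $\eps$. Let $J$ be the graph whose vertices are the vertices of $H$ and the colors, in which we join non-adjacent vertices of $H$, and join each $v$ to the colors of $L(v)$. Take an $\eps'$-regular partition of $J$ into \emph{vertex clusters} and \emph{color clusters} of equal size $\mu t$, with $\mu\le\eps/8$, and ignore the exceptional set.

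Two distinct vertex clusters form a \emph{full} pair if they are irregular or have density at most $d$ in $J$. They form a \emph{half} pair if they are not full and have density at most $1/2+d$ in $J$. A color cluster is \emph{available} to a vertex cluster $i$ if their pair is regular of density more than $d$. Let $\ell_i$ be $\mu$ times the number of clusters available to $i$.

For a set $Z$ of vertex clusters, let $b(Z)$ be the sum of $\mu^2$ for each full pair in $Z$ and $\mu^2/2$ for each half pair in $Z$. The hypothesis gives $b(Z)\le\mu\sum_{i\in Z}(\ell_i-\eps/2)+O(d)$. Hence each set $Z$ violating
\begin{equation}\label{eq:b}
b(Z)\le\mu\sum_{i\in Z}(\ell_i-\eps/4)
\end{equation}
has $\mu|Z|=O(d)$. A union of disjoint violating sets is violating. So after discarding a maximal violating set, if there is one, \eqref{eq:b} holds for all $Z$. Put $\ell_i'=\ell_i-\eps/8>0$.

A \emph{pattern} for a color cluster is a pair $X\subseteq Y$ of sets of vertex clusters to which it is available, such that $Y$ contains no full pair and $X$ contains no half pair. It covers the clusters of $X$ twice and those of $Y\setminus X$ once. We claim that every color cluster can be given a random pattern so that each vertex cluster belongs to each $Y$ with probability at most $8\mu/\eps$, and is covered at least once in expectation by all the patterns together.

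By the minimax theorem, it suffices to satisfy the covering condition on average with respect to given weights $w_i\ge0$. Order the vertex clusters by non-increasing $w_i/\ell_i'$. Let $f_i$ and $h_i$ be $\mu$ times the numbers of earlier clusters that form a full pair and a half pair with $i$, respectively. Represent the color clusters by disjoint intervals of length $\mu$, and let $\Omega_i$ be the union of those available to $i$.

Choose $\tau\in(0,2]$ with density $\tau/2$. For each $i$ in order, choose sets $X_i\subseteq Y_i\subseteq\Omega_i$ as follows. The set $Y_i$ must avoid $Y_j$ for the earlier full partners $j$, and $X_i$ must avoid $X_j$ for the earlier half partners $j$.
\begin{itemize}
\item If $f_i+h_i+\mu\le\tau\ell'_i$, let $X_i=Y_i$ have measure $\mu/\tau$.
\item Otherwise, if $f_i+\mu\le\tau\ell'_i$, let $Y_i$ have measure $\mu/\tau$ and let $X_i=\emptyset$.
\item Otherwise, let both sets be empty.
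\end{itemize}
In the first two cases the permitted region has measure at least $\mu/\tau+\eps/8$, and we choose $Y_i$ at random so that all its points are equally likely to be included. Since $\mathbb E[1/\tau]=1$, each point lies in $Y_i$ with probability at most $8\mu/\eps$. A random point of an interval now defines a random pattern for its color cluster. The expected number of times that $i$ is covered is
\[\frac{\mathbb E(|X_i|+|Y_i|)}{\mu}\ge\frac12\Bigl(2-\frac{f_i+h_i+\mu}{\ell_i'}\Bigr)+\frac12\Bigl(2-\frac{f_i+\mu}{\ell_i'}\Bigr)=1+\frac{a_i}{\ell_i'},\]
where $a_i=\ell_i'-\mu-f_i-h_i/2$. By \eqref{eq:b}, the sum of the $a_i$ over every initial segment is non-negative. Partial summation gives $\sum_i w_ia_i/\ell_i'\ge0$, which proves the claim.

Cut every pattern into patterns on at most $r$ clusters. The expected number of pieces is at most $1+O(1/r)$. We can therefore list, for each color cluster, at most $(1-d)\mu t$ such small patterns, so that each vertex cluster is covered at least $(1-O(1/r))\mu t$ times altogether.

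We realize the listed patterns one by one, omitting from them any vertex cluster with fewer than $d\mu t$ uncolored vertices. To realize $(X,Y)$, we find a clique of $J$ consisting of an unused color of the given color cluster, one uncolored vertex from each cluster of $Y\setminus X$, and two from each cluster of $X$. Choose the color and the single vertices first, each typical with respect to the remaining candidate sets. Then treat the clusters of $X$ in turn. There are more than $ct$ typical candidates in the current cluster, so two of them are non-adjacent in $H$. Each of the two is adjacent in $J$ to at least a $(1/2+d-\eps')$-fraction of every remaining candidate set, so at least a $d$-fraction survives. As $\eps'\ll d,1/r$, the process succeeds, and we give the chosen color to the chosen vertices. In the end only $O(t/r)$ vertices are uncolored.
\end{proof}

We look for immersions in dense graphs through a fractional model. A \emph{weighted graph} $W$ has a finite set $V$ of \emph{nodes}, masses $\mu(v)\ge0$, and symmetric densities $p(u,v)\in[0,1]$, where $u=v$ is allowed. Nodes of mass zero are ignored. Put $\cp(u,v)=p(u,v)\mu(u)\mu(v)$, and extend $\mu$ and $\cp$ additively to sets. The \emph{mass} of $W$ is $\mu(V)$ and its \emph{weight} is $\cp(V,V)$. Let $\deg_Uv=\sum_{u\in U}p(v,u)\mu(u)$ and $\deg v=\deg_Vv$. A \emph{refinement} of $W$ divides nodes into parts, which share their mass and inherit their densities.

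A \emph{routing} is a finite family of directed walks with at least one step and with non-negative weights, invariant under reversal, such that the steps from $u$ to $v$ have total weight at most $\cp(u,v)$. We say that $W'$ is \emph{immersed} in $W$ if its nodes, with their masses, are some of the nodes of a refinement of $W$, and this refinement has a routing in which the walks from $u$ to $v$ have total weight $\cp_{W'}(u,v)$ for all nodes $u,v$ of $W'$. A routing passes to a further refinement if each occurrence of a node is replaced independently by a random part of it, chosen proportionally to mass. Substituting walks for steps then shows that this relation is transitive. We say that $W$ \emph{has a unit clique} if a weighted graph of mass $1$ with all densities equal to $1$ is immersed in it.

The next lemma follows the rounding method of Haxell and R\"odl~\cite{HR}. It uses Pippenger's theorem (see~\cite{AS}): for all $r,K,d>0$ there is $\zeta>0$ such that, for large $D$, an $r$-uniform hypergraph with maximum degree at most $KD$, codegrees at most $\zeta D$, and all but a $\zeta$-fraction of degrees in $(1\pm\zeta)D$ has a matching covering all but a $d$-fraction of its vertices.

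\begin{lemma}\label{lem:round}
Let $C,\eta>0$, let $T$ be large, and let $H$ have between $T/4$ and $CT$ vertices. There are a partition $(V_u)$ of $V(H)$ into a bounded number of parts and a weighted graph $W$ with $\mu(u)=|V_u|/T$ such that
\begin{itemize}
\item[\rm(a)] $\bigl|e(X,Y)-\sum_{u,v}p(u,v)|X\cap V_u||Y\cap V_v|\bigr|\le\eta T^2$ for all $X,Y\subseteq V(H)$, and
\item[\rm(b)] if $W$ has a unit clique, then $H$ contains an immersion of $K_{\lceil(1-\eta)T\rceil}$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\eps'\ll d\ll\eta,1/C$ and an equitable $\eps'$-regular partition with at least $1/d$ parts. Let $p(u,v)$ be the density of the pair if $u\ne v$ and the pair is regular of density at least $d$, and let it be zero otherwise. Then (a) holds.

Suppose that $W$ has a unit clique. By merging parts, we may assume that each node $u$ is divided only into a part $u^+$ in the clique and a part $u^-$ outside it. Divide $V_u$ accordingly. Discard the walks whose ends coincide, shorten the others to paths, and keep one direction of each. Discard also the paths longer than $1/d$, and those meeting a part of relative size less than $d$. If the paths from $u^+$ to $v^+$ with more than one step carry less than a $d$-fraction of $\mu(u^+)\mu(v^+)$, discard them too. Since the weight of $W$ is at most $C^2$, the total weight lost is $O_C(d)$. The number of paths is bounded, so at a further cost of $d$ we may assume that their weights are bounded away from zero.

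Distribute the edges of $H$ at random so that each step of a path of weight $z$ receives $(z+o(1))T^2$ edges of the corresponding pair. For a path with one step, keep these edges as they are. Regard all other pairs of $V_{u^+}\times V_{v^+}$ as new red edges, and distribute them at random so that each longer path of weight $z$ between $u^+$ and $v^+$ receives $(z+o(1))T^2$ of them.

For a longer path, consider the hypergraph whose vertices are the edges it received, and whose hyperedges are the cycles that follow the path and close up with a red edge. These cycles have length at most $1/d+1$ and run through random subgraphs, with asymptotically equal numbers of edges, of regular pairs of density at least $d/2$. By the counting lemma and concentration, all but an arbitrarily small fraction of the degrees are arbitrarily close to their mean $D$, provided $\eps'$ is small. All degrees are $O_d(D)$, and the codegrees are $O(D/T)$. By Pippenger's theorem, edge-disjoint cycles cover all but a $d$-fraction of the red edges.

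Hence $H$ contains an immersion of a graph with $(1+o(1))T$ vertices and $O_C(d)T^2$ non-edges, and Lemma~\ref{lem:almost} applies.
\end{proof}

We give two ways of finding a unit clique. In the first, a walk leaves a node and immediately returns to another part of the same node, so no connectivity assumption is needed.

\begin{lemma}\label{lem:hub}
Let $A$ and $M$ be disjoint sets of nodes of $W$, where every node of $M$ has degree at least $1$. Then $W$ has a unit clique if either
\begin{itemize}
\item[\rm(i)] $p=1$ on $A\times(A\cup M)$, $\mu(A)\ge1/2$ and $2\mu(A)+\mu(M)\ge2$, or
\item[\rm(ii)] $\mu(A)\le1$, $\mu(M)\ge5$ and $\deg_Av\ge3/4$ for all $v\in M$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume that $b=1-\mu(A)$ is positive and, after refining, that $\mu(M)=2b$. Halve each node of $M$ into $v\in B$ and $v'\in B'$. We complete $A\cup B$ to a clique. Per unit of mass, $v\in B$ must start walks of weight $b-\deg_Bv$, which is at most its degree outside $A\cup B$. Let these walks step to nodes $w\notin A\cup B$ proportionally to capacity, and from $w$ to $v'$ unless $w\in B'$. All capacities are respected. Per unit of mass, $v'$ receives weight at most $\deg_Bv+(b-\deg_Bv)=b$. For each missing pair, start such a walk at both ends and join the two through a random node of $A$. This is possible because $b\le\mu(A)$.

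(ii) Assume that $\mu(M)=5$, and divide each node of $M$ into $v\in B$ and $v'\in B'$ in the ratio $1:4$. We complete $B$ to a clique. The walks from $v$ step to nodes $w\notin B$ proportionally to capacity, and then to $v'$. The second steps use at most half of any capacity inside $B'$, and at most a quarter of any other capacity. Join $u'$ and $v'$ through $a\in A$ chosen proportionally to $p(u,a)p(v,a)\mu(a)$. These numbers sum to at least $1/2$, so this uses at most half of each capacity between $B'$ and $A$.
\end{proof}

In the second, we use the fact that the cut condition is sufficient for a fractional multicommodity flow with three terminals (see~\cite[Chapters 71 and 72]{Sch}).

\begin{lemma}\label{lem:three}
Let $0<\kappa<1$, and let $W$ satisfy
\begin{equation}\label{eq:roots}
\sum_{v:\ \deg v\ge1}\mu(v)\min(1,\kappa\deg v)\ge1.
\end{equation}
Suppose that every set $U$ of nodes with $s=\mu(U)\le\mu(V)/2$ satisfies
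\begin{equation}\label{eq:cut}
(1-\kappa)^2\cp(U,V\setminus U)\ge\tfrac13\min\bigl(1,\tfrac{s}{1-\kappa}\bigr).
\end{equation}
Then $W$ has a unit clique.
\end{lemma}
\begin{proof}
Choose numbers $0\le\xi_v\le\mu(v)\min(1,\kappa\deg v)$ with sum $1$, vanishing when $\deg v<1$. The clique will consist of a part $v^+$ of mass $\xi_v$ of each node $v$. Inside $v^+$, take a part $v^*$ of mass $\xi_v/\deg v$ (zero if $\xi_v=0$). Let $v^\circ$ be all of $v$ outside $v^*$; it has mass at least $(1-\kappa)\mu(v)$. It suffices to route weight $\xi_a\xi_b$ from $a^*$ to $b^*$ for all $a,b$, since we may afterwards refine $v^\circ$ and merge the two pieces of $v^+$.

Use all the capacity between $a^*$ and $b^*$ directly. This leaves the demand $\xi_a\xi_bD(a,b)$, where $D(a,b)=1-p(a,b)/(\deg a\deg b)\in[0,1]$. The total capacity at $a^*$ is $\xi_a$. So its capacity to $u^\circ$ equals $\xi_a\tau_a\pi_a(u)$, where $\tau_a=\sum_b\xi_bD(a,b)$ and $\pi_a$ is the probability distribution proportional to $p(a,u)\mu(u^\circ)$. Note that $\pi_a(u)\le\mu(u)/(1-\kappa)$.

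Given nodes $a_1,a_2,a_3$ in the support of $\xi$, form an undirected network on $V$ with capacities $6(1-\kappa)^2\cp(u,v)$. Add terminals $z_1,z_2,z_3$ with demands $D(a_i,a_j)$. Join $z_i$ to each $u$ with capacity $\Delta_i\pi_{a_i}(u)$, where $\Delta_i=\sum_{j\ne i}D(a_i,a_j)\le2$. For the cut around $\{z_1\}\cup U$, the cut condition reads
\[6(1-\kappa)^2\cp(U,V\setminus U)\ge\Delta_1\pi_{a_1}(U)-\Delta_2\pi_{a_2}(U)-\Delta_3\pi_{a_3}(U).\]
The right side is at most $2$ and at most $2\mu(U)/(1-\kappa)$. Since $\Delta_1\le\Delta_2+\Delta_3$, it is also at most $2\mu(V\setminus U)/(1-\kappa)$. So \eqref{eq:cut} gives the cut condition, and the flow exists. It does not pass through any terminal, as the edges at a terminal are saturated by its own demands.

Identify $z_i$ with $a_i^*$ and $u$ with $u^\circ$. Add up these flows, in both directions, over all ordered triples with coefficients $\xi_{a_1}\xi_{a_2}\xi_{a_3}/6$. The load from $u^\circ$ to $v^\circ$ is at most $(1-\kappa)^2\cp(u,v)$, the load from $a^*$ to $u^\circ$ is $\xi_a\tau_a\pi_a(u)$, and all demands are met.
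\end{proof}

We combine the two lemmas with the method of splitting off a vertex along a matching in the complement of its neighborhood, used in~\cite{DDFMMS,DY}. The conclusion is that, slightly below average degree $2$, the only obstruction is a very unbalanced and nearly complete bipartite graph. From now on, $N=10^{10}$ and $\delta=10^{-12}$.

\begin{lemma}\label{lem:weighted}
Let $W$ have mass $n\ge2/5$ and weight at least $(2-\delta)n-1/2$. If $W$ has no unit clique, then a refinement of $W$ has disjoint sets $A$ and $M$ with $\mu(A)\le1$, $\mu(M)\ge N/2$ and $\deg_Av\ge1-10^{-7}$ for all $v\in M$.
\end{lemma}
\begin{proof}
Let $\Phi(x)=2x-g(x)$, where
\[g(x)=\begin{cases}2x-x^2&\text{if }0\le x\le1,\\ 1&\text{if }1\le x\le2,\\ \frac x2\bigl(1-\ln\frac x2\bigr)&\text{if }2\le x\le10/3,\\ g_0+\delta\max(0,x-N)&\text{if }x\ge10/3,\end{cases}\]
and $g_0=\frac53(1-\ln\frac53)=0.8152\ldots$. The function $g$ is continuous, decreases on $[2,10/3]$, and is at least $g_0$ on $[1,\infty)$. Since $g(n)>\delta n+1/2$, the weight of $W$ exceeds $\Phi(n)$. A weighted graph of mass $x\le1$ has weight at most $x^2=\Phi(x)$, so $n>1$.

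Decrease the masses of the nodes so as to minimize the total mass $n$, subject to $n\ge1$ and weight at least $\Phi(n)$. Then $n>1$, as otherwise we have a unit clique, and so the weight equals $\Phi(n)$. Removing a small part of a node shows that every degree is at least $\Phi'(n)/2$, where $\Phi'$ is the left derivative. In particular, all degrees are at least $1$ if $n\le N$. Moreover, each proper subset $U$ of mass $s$ has $\cp(U,U)\le\Phi(s)$, and thus
\[2\cp(U,V\setminus U)\ge\Gamma:=g(s)+g(n-s)-g(n).\]

\emph{Case 1: $n\le10/3$.} Minimize $n$ again under the same constraints, this time over all immersed weighted graphs that have at most one node inside each node of $W$. The minimum exists: we may merge the unused parts and shorten the walks, so immersion is a closed condition on finitely many bounded variables. As before, $n>1$, the weight is $\Phi(n)$, and all degrees are at least $1$.

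Let $z$ be a node of minimum degree $d\le\Phi(n)/n$, and put $m(u)=p(z,u)\mu(u)$. Choose a symmetric function $y(u,v)\ge0$, supported on pairs of density less than $1$, such that $\sum_vy(u,v)\le m(u)$ for all $u$ and the total $d-q=\sum_{u,v}y(u,v)$ is maximum. For small $\zeta>0$, remove a part of $z$ of mass $\zeta$, after routing weight $(\zeta-O(\zeta^2))y(u,v)$ through it from $u$ to $v$. This yields an immersed weighted graph of weight $\Phi(n)-\zeta(d+q)-O(\zeta^2)$. By minimality,
\[d+q\ge\Phi'(n)\ge\max\bigl(2,\ \Phi(n)/n+1/2\bigr),\]
and in particular $q\ge1/2$.

For a set $Z$ of nodes, let $F(Z)$ consist of the nodes that have density less than $1$ to some node of $Z$. The symmetry of $y$ is no restriction, so the deficiency form of Hall's theorem gives a set $Z$ with $m(Z)-m(F(Z))=q$. Put $A=Z\setminus F(Z)$. Then $F(A)\subseteq F(Z)\setminus Z$, and hence $m(A)-m(F(A))\ge q$. For $M=V\setminus(A\cup F(A))$ we have $p=1$ on $A\times(A\cup M)$, $\mu(A)\ge q\ge1/2$, and
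\[2\mu(A)+\mu(M)\ge2m(A)+m(M)\ge d+q\ge2.\]
Lemma~\ref{lem:hub}(i) gives a unit clique, a contradiction.

\emph{Case 2: $10/3<n\le N$.} Put $\kappa=1/\Phi(n)=1/(2n-g_0)<0.171$. All degrees lie between $1$ and $n\le1/\kappa$, so \eqref{eq:roots} holds. For $s\le n/2$ we have $\Gamma\ge g(s)$, and we verify \eqref{eq:cut} in three ranges.
\begin{itemize}
\item If $s\le2$, then $g(s)\ge(1-\kappa^2)\min(1,s/(1-\kappa))$, and $(1-\kappa^2)(1-\kappa)^2>0.667$.
\item If $2<s\le2.9$, then $n>4$, so $\kappa<0.14$ and $(1-\kappa)^2g(s)>0.739\cdot0.911>2/3$.
\item If $s>2.9$, then $n>5.8$, so $\kappa<0.093$ and $(1-\kappa)^2g(s)>0.822\cdot0.815>2/3$.
\end{itemize}
Lemma~\ref{lem:three} gives a unit clique, a contradiction.

\emph{Case 3: $n>N$.} For $s\le n/2$ we have $\Gamma\ge g(s)-\delta s\ge0.8\min(1,s)$. Thus \eqref{eq:cut} holds with $\kappa=1/100$, and so \eqref{eq:roots} fails. Let $A$, $B$ and $M_0$ be the sets of nodes with degree in $[100,\infty)$, $[1,100)$ and $[0,1)$, respectively. Then $\mu(A)<1$ and $\cp(B,V)<100$. Summing degrees over the three sets, we get
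\[(2-\delta)n-1\le\Phi(n)\le\bigl(101+\cp(A,M_0)\bigr)+100+n.\]
Therefore $\cp(A,V)\ge(1-\delta)n-202$. Since $\deg_Av\le1$ for all $v$, the nodes with $\deg_Av<1-10^{-7}$ have total mass at most $10^7(\delta n+202)\le n/4$. Let $M$ consist of all other nodes outside $A$.
\end{proof}

Graphs with many more than $t$ vertices are handled by expansion. The notion we use goes back to Koml\'os and Szemer\'edi~\cite{KoSz}, and was applied to immersions in~\cite{LWY}.

\begin{lemma}\label{lem:expander}
For all $0<\eps,\eta<1$ there is $C$ such that the following holds for large $t$. Let $H$ be a graph with $n\ge Ct$ vertices and no immersion of $K_t$, such that
\begin{equation}\label{eq:exp}
e(U,V(H)\setminus U)\ge\frac{\eps t|U|}{\ln^2(\mathrm e+|U|/t)}\quad\text{whenever }|U|\le n/2.
\end{equation}
Then there is a set $A$ of at most $(1+\eta)t$ vertices such that the vertices outside $A$ of degree at least $(1+\eta)t$ have degree sum at most $\eps tn$.
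\end{lemma}
\begin{proof}
Implicit constants depend only on $\eps$. Put $\nu=n/t$ and $\kappa=\nu^{-1/2}$. Let $x(a)=\min(1,\kappa\deg a/t)$ if $\deg a\ge(1+\eta)t$, and $x(a)=0$ otherwise. If $\sum_ax(a)<(1+\eta/2)t$, then $A=\{a:x(a)=1\}$ is as required. Otherwise, decrease $x$ so that its sum equals $(1+\eta/2)t$. We will find an immersion of $K_t$.

Write $\vol U$ for the degree sum of $U$. The minimum degree is at least $\eps t/2$, and $e(U)\le12t|U|$ for all $U$ by~\cite{DY}. Thus $\vol H=\Theta(\nu t^2)$. Applying \eqref{eq:exp} and this bound to the side of a cut with fewer vertices, we obtain
\[|\partial U|=\Omega\bigl(\vol U/\ln^2(\mathrm e+\vol U/t^2)\bigr)\quad\text{whenever }\vol U\le\tfrac12\vol H.\]

We first estimate the mixing of the lazy random walk, as in~\cite{GMT}. For a distribution $q$, put $\|q\|^2=\sum_vq(v)^2/\deg v$ and $u=\|q\|^2-1/\vol H$. Let $h(v)=q(v)/\deg v$. One lazy step decreases $u$ by at least $\frac12\sum_{vw\in E(H)}(h(v)-h(w))^2$. The function $\max(0,h-u/4)$ has degree-weighted variance at least $u/2$, and its support has volume at most $4/u$. By Cheeger's inequality, the step therefore multiplies $u$ by at most $1-\Omega(\ln^{-4}(\mathrm e+4/(ut^2)))$. Consequently, if $\|q\|=O(1/t)$ initially, then after $j$ lazy steps
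\begin{equation}\label{eq:mix}
u=O(t^{-2})\exp(-\Omega(j^{1/5})).
\end{equation}
After $\ell=\lceil\ln^6\nu\rceil$ steps, the total variation distance from the stationary distribution is at most $\sqrt{u\vol H}\le1/\nu$.

Make each vertex $a$ a \emph{root} with probability $x(a)$, and let each root select a uniformly random set of $T=\lfloor(1+\eta)t\rfloor$ incident edges, all independently. With probability $1-o(1)$, the number of roots is between $(1+\eta/3)t$ and $T$. In that event, each root assigns distinct selected edges to the other roots.

For each pair of roots, start a walk at each of the two: traverse the assigned edge, take one non-lazy random step, and then take $\ell$ lazy steps. Given the first edge, the distribution after the non-lazy step has norm $O(1/t)$. So we can couple the two walks to end at the same vertex with probability at least $1-2/\nu$. Given the first edges, we do this independently for different pairs.

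Let $f_1(e)\le2$ be the number of roots selecting the edge $e$. Let $f_a(e)$ be the conditional expected number of later traversals of $e$ by $T$ such walks starting with the edges selected by $a$, or zero if $a$ is not a root. The vectors $f_a$ are independent; let $f_2$ be their sum. The conditional expected number of pairs that share an edge with another pair is at most
\begin{equation}\label{eq:coll}
2|\{e:f_1(e)=2\}|+2\|f_1\|_2\|f_2\|_2+\|f_2\|_2^2.
\end{equation}

An edge is selected from a given end with probability at most $2\kappa$. Hence the first term has expectation $O(\kappa t^2)$, and by stationarity $\mathbb Ef_2(e)=O(\kappa\ell)$ for all $e$. As $\sum_e\mathbb Ef_2(e)=O(\ell t^2)$, we get $\|\mathbb Ef_2\|_2^2=O(\kappa\ell^2t^2)$.

The uniform distribution on $T$ vertices has norm $O(1/t)$, and the edge probabilities of one step from a distribution $q$ have Euclidean norm at most $2\|q\|$. So \eqref{eq:mix} gives $\|f_a\|_2=O(1+\ell/\sqrt\nu)=O(1)$. By independence,
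\[\mathbb E\|f_2\|_2^2=O(\kappa\ell^2t^2+t).\]
Also $\mathbb E\|f_1\|_2^2=O(t^2)$. Thus the expectation of \eqref{eq:coll} is an arbitrarily small multiple of $t^2$ when $C$ and $t$ are large. For some outcome, all but $\eta^2t^2/900$ pairs of roots are joined by edge-disjoint paths, and Lemma~\ref{lem:almost} gives an immersion of $K_t$.
\end{proof}

\section{The Proof of Theorem~\ref{main}}\label{sec:main}

The plan is as follows. In a minimal counterexample, Lemma~\ref{lem:list} shows that a set of $O(t)$ vertices with a small boundary has average degree about $2t$. Lemmas~\ref{lem:weighted} and~\ref{lem:expander} then show that every set with at least $t/2$ vertices and a small boundary contains a subgraph resembling the extremal example $K_{t-1,m}$. Approximate arguments are of no use in such a subgraph, since its large side may consist of vertices of degree exactly $t-1$. So we choose one of these subgraphs through a Gomory--Hu tree, take $t$ vertices of its large side, and route \emph{every} edge leaving them to its small side.

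Fix $\gamma=10^{-5}$, $K=10^4$, $\eta=10^{-13}$ and $\eps=\eta^3$, and choose $c\ll1/C\ll\eps$. Suppose that $G$ and $t$ contradict Theorem~\ref{main}. As $1\le\omega(G)\le ct$, the integer $t$ is as large as we need. Fix lists of size $t-1$ from which $G$ cannot be colored. Passing to an induced subgraph, we assume that every proper induced subgraph of $G$ can be colored from them. In particular, $G$ has minimum degree at least $t-1$, and so
\begin{equation}\label{eq:small}
|\partial Z|\ge t|Z|/2\quad\text{whenever }|Z|<t/2.
\end{equation}

\begin{lemma}\label{lem:critical}
Let $U\subseteq V(G)$.
\begin{itemize}
\item[\rm(a)] If $|U|\le Ct$, then $e(U)+|\partial U|\ge(1-\eps)t|U|$.
\item[\rm(b)] If all vertices of $U$ have degree at most $(1+2\eta)t$ in $G$, then $e(U)\le1000\eta t|U|$.
\end{itemize}
\end{lemma}
\begin{proof}
For non-empty $U'\subseteq U$, color $G-U'$. This leaves lists of size at least $t-1-e(\{v\},V(G)\setminus U')$ from which $G[U']$ cannot be colored.

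If (a) fails, choose $U'\subseteq U$ minimizing $e(U')+|\partial U'|-(1-\eps)t|U'|$; it is non-empty. For $X\subseteq U'$, comparison with $U'\setminus X$ gives
\[e(X)+e(X,V(G)\setminus U')\le(1-\eps)t|X|.\]
Hence Lemma~\ref{lem:list}, applied with $\eps/2$, colors $G[U']$.

If (b) fails, choose $U'$ so that $G[U']$ has minimum degree at least $1000\eta t$. The list of each vertex $v$ has size at least $\deg_{G[U']}v-2\eta t-1$, and Theorem~\ref{thm:KP} colors $G[U']$.
\end{proof}

\begin{definition}
A set $R\subseteq V(G)$ is \emph{secluded} if $|R|\ge t/2$ and $|\partial R|\le t^2/10$. A \emph{bundle} is a pair $(A,X)$ of disjoint sets with $|A|\le(1+\gamma)t$ and $|X|=Kt$, such that every vertex of $X$ has at least $(1-\gamma)t$ neighbors in $A$ and has degree at most $(1+\gamma)t$ in $G$.
\end{definition}

\begin{lemma}\label{lem:bundle}
Every secluded set contains a bundle.
\end{lemma}
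\begin{proof}
Let $R$ be secluded. If $|R|\le Ct$, put $P=R$. Otherwise, start with the single part $R$. As long as some part with more than $Ct$ vertices induces a graph violating \eqref{eq:exp}, split it along a violating cut, and charge the edges of the cut equally to the vertices of the smaller side. The sizes of the sides in which a vertex is charged at least halve each time, and all but the last exceed $Ct$. So each vertex is charged at most $2\eps t$. The boundaries of the final parts have total size at most $t^2/10+4\eps t|R|\le5\eps t|R|$. Let $P$ be a part with $|\partial P|\le5\eps t|P|$. In both cases $|P|\ge t/2$, by \eqref{eq:small}. Put $H=G[P]$.

Suppose first that $|P|>Ct$, and let $A$ be given by Lemma~\ref{lem:expander}. Let $X_0$ be the set of vertices of $P\setminus A$ of degree at most $(1+2\eta)t$ in $G$. Every other vertex of $P\setminus A$ either has degree at least $(1+\eta)t$ in $H$, or has smaller degree in $H$ and meets more than $\eta t$ edges of $\partial P$. So there are at most $6\eps|P|/\eta$ such vertices, and their degree sum in $H$ is at most $11\eps t|P|/\eta$. In particular, $|X_0|\ge|P|/2$. By Lemma~\ref{lem:critical}(b), the vertices of $X_0$ have on average at most $2001\eta t$ neighbors in $V(G)\setminus A$. At least half of them thus have at least $(1-\gamma)t$ neighbors in $A$, which gives a bundle.

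Now suppose that $|P|\le Ct$. We have $|\partial P|\le t^2/10+5\eps t|P|$. Let $Z$ be the set of vertices of degree at most $2t$ in $H$ that meet more than $\gamma t/10$ edges of $\partial P$. Deleting at most $\lceil50\eps|P|/\gamma\rceil$ of them leaves a set $P_0$ with $|Z\cap P_0|\le t/\gamma$. By Lemma~\ref{lem:critical}(a),
\[e(P_0)\ge(1-\eta)t|P_0|-t^2/10.\]
Apply Lemma~\ref{lem:round} to $H$ with $T=(1+\eta)t$ and error $\eta/2$. The resulting weighted graph $W$ has no unit clique. Refine it according to $P_0$. The part corresponding to $P_0$ has mass $n\ge2/5$ and weight at least $(2-\delta)n-1/2$, so Lemma~\ref{lem:weighted} gives sets $A$ and $M$ inside it. By Lemma~\ref{lem:hub}(ii), the nodes of $M$ with degree at least $1$ in $W$ have mass less than $5$. Remove them from $M$.

Choose disjoint sets $A',M'\subseteq P_0$ that meet the parts of the partition as prescribed by the masses of $A$ and $M$, rounding down. Then $|A'|\le T$ and $|M'|\ge Nt/3$, and Lemma~\ref{lem:round}(a) gives
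\[e(M',A')\ge(1-10^{-7})T|M'|-\eta T^2\quad\text{and}\quad e(M',P)\le T|M'|+\eta T^2.\]
So the non-negative quantity $T-e(\{x\},A')+e(\{x\},P\setminus A')$ has average at most $3\cdot10^{-7}t$ over $x\in M'$. It is therefore at most $\gamma t/10$ for at least half of the vertices of $M'$. Any $Kt$ of these that lie outside $Z$ form a bundle with $A'$.
\end{proof}

Next we decide which bundle to use. Let $R_1,\ldots,R_m$ be a maximal family of pairwise disjoint inclusion-minimal secluded sets; $m\ge1$ because $V(G)$ is secluded. Every secluded set meets some $R_i$, and $|R_i|\ge t$ by Lemma~\ref{lem:bundle}.

If $Z\subseteq R_i$ and $|R_i\setminus Z|\ge t/2$, then $|\partial(R_i\setminus Z)|\ge|\partial R_i|$ by minimality, that is,
\begin{equation}\label{eq:heal}
e(Z,R_i\setminus Z)\ge e(Z,V(G)\setminus R_i).
\end{equation}
Hence, if a cut splits $R_i$, then moving the smaller part of $R_i$ to the other side does not increase the size of the cut. We call this \emph{healing} $R_i$.

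If $m=1$, put $U=V(G)$. Otherwise, contract each $R_i$ to a terminal, and take a leaf of a Gomory--Hu tree for these terminals (see~\cite[Section 15.4]{Sch}). After renumbering, we obtain a set $U\supseteq R_1$, disjoint from $R_2,\ldots,R_m$, such that
\begin{equation}\label{eq:leaf}
|\partial Y|\ge|\partial U|\quad\text{whenever the cut $\partial Y$ separates $R_1$ from $R_2$.}
\end{equation}
Healing shows that this includes cuts that split other sets $R_i$.

Let $(A,X)$ be a bundle in $R_1$. At most $8\gamma t$ vertices of $A$ have fewer than $3|X|/4$ neighbors in $X$; remove them from $A$. Now each vertex of $X$ has at least $(1-9\gamma)t$ neighbors in $A$ and at most $10\gamma t$ other neighbors.

Choose a uniformly random set $S\subseteq X$ of size $t$. \emph{Reserve} each edge between $A$ and $X\setminus S$ independently with probability $1/10$. Only $O(t^2)$ vertices have a neighbor in $X$. By the inequalities of Markov and Chernoff, we can therefore fix an outcome in which
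\begin{itemize}
\item[(i)] $e(S,V(G)\setminus U)\le|\partial U|/10$,
\item[(ii)] each vertex $y\notin S$ has at most $(\deg y)/100$ neighbors in $S$,
\item[(iii)] at each vertex, at most a ninth of its edges between $A$ and $X\setminus S$ are reserved, and
\item[(iv)] any two vertices of $A$ have more than $6t$ common neighbors along reserved edges.
\end{itemize}

\begin{lemma}\label{lem:fan}
There are $|\partial S|$ edge-disjoint paths from $S$ to $A$, one starting with each edge of $\partial S$, such that no reserved edge is used and at most $3t$ paths end at each vertex.
\end{lemma}
\begin{proof}
Let $\partial'Y$ be the set of unreserved edges of $\partial Y$. If the paths do not exist, then by Menger's theorem some $Y\subseteq V(G)\setminus S$ satisfies $|\partial'(S\cup Y)|+3t|Y\cap A|<|\partial S|$. The sets $S$ and $A$ and all reserved edges lie inside $R_1$, so by healing we may assume that $Y$ splits none of $R_2,\ldots,R_m$. The inequality is equivalent to
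\begin{equation}\label{eq:viol}
|\partial'Y|+3t|Y\cap A|<2e(S,Y).
\end{equation}

We first show that $\partial Y$ is small. Since $e(S,Y)\le t|Y\cap A|+10\gamma t^2$, we have $|\partial'Y|<20\gamma t^2$ and $|Y\cap A|<20\gamma t$. Each vertex of $Y\cap X$ then meets at least $t/2$ edges of $\partial'Y$, so $|Y\cap X|<40\gamma t$. By (iii), each vertex of $Y\cap(A\cup X)$ meets at least four times as many edges of $\partial'Y$ as reserved edges. Thus
\begin{equation}\label{eq:Y}
|\partial Y|\le\tfrac54|\partial'Y|<25\gamma t^2.
\end{equation}

Put $Y_1=Y\cap U$ and $Y_2=Y\setminus U$. We claim that $|Y_1|<200\gamma t$. Let $Z=Y\cap R_1$. The set $R_1\setminus Z$ contains most of $X$, so \eqref{eq:heal} gives $|\partial Z|\le2|\partial Y|$ and $|\partial(Y\setminus Z)|\le|\partial Y|$.

Let $Z'=Y_1\setminus Z$. By submodularity,
\[|\partial Z'|\le|\partial(Y\setminus Z)|+|\partial U|-|\partial(U\cup Y)|.\]
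Call $Y$ \emph{far} if $m\ge2$ and $R_2\subseteq Y$. By \eqref{eq:leaf}, we have $|\partial U|\le|\partial(Y\setminus Z)|\le|\partial Y|$ if $Y$ is far, and $|\partial U|\le|\partial(U\cup Y)|$ otherwise. In both cases $|\partial Z'|\le2|\partial Y|$.

The set $Z$ is a proper subset of $R_1$, and $Z'$ meets no $R_i$, so neither of them is secluded. Hence both have fewer than $t/2$ vertices, and the claim follows from \eqref{eq:small} and \eqref{eq:Y}.

By \eqref{eq:heal} and \eqref{eq:leaf}, we have $|\partial(U\setminus Y_1)|\ge|\partial(U\setminus Z')|\ge|\partial U|$. This means that at least half of the edges of $\partial Y_1$ end in $U\setminus Y_1$. Let $D$ be the degree sum of $Y_1$. The claim and (ii) give
\[e(Y_1,U\setminus Y_1)\ge0.49D\quad\text{and}\quad e(S,Y_1)\le0.01D.\]

If $Y$ is far, then $|\partial Y|\ge0.49D\ge10e(S,Y_1)$, and $|\partial Y|\ge|\partial U|\ge10e(S,Y_2)$ by (i). So $2e(S,Y)\le\frac25|\partial Y|\le|\partial'Y|$, contradicting \eqref{eq:viol}.

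If $Y$ is not far, then $|\partial(U\cup Y_2)|\ge|\partial U|$ implies
\[e(Y_2,V(G)\setminus(U\cup Y_2))\ge e(Y_2,U)\ge e(S,Y_2).\]
Together with the edges from $Y_2$ to $S$, this gives $2e(S,Y_2)$ edges of $\partial'Y$ at $Y_2$. By (iii), there are at least $(0.49-1/9)D\ge2e(S,Y_1)$ edges of $\partial'Y$ at $Y_1$. This again contradicts \eqref{eq:viol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use $S$ as the set of branch vertices, and join its adjacent pairs by their edges. Each $s\in S$ has degree at least $t-1$, so it starts at least as many paths of Lemma~\ref{lem:fan} as it has non-neighbors in $S\setminus\{s\}$. For each non-adjacent pair of $S$ in turn, take an unused path from each of its two vertices, ending at $a,a'\in A$. If $a\ne a'$, join them by two unused reserved edges through a common neighbor. This is possible by (iv), since at most $3t$ reserved edges are ever used at each vertex of $A$. The resulting trails are edge-disjoint, and they contain the paths of an immersion of $K_t$ in $G$. This contradiction completes the proof.
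\end{proof}

\end{document}
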